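\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\Stab}{\operatorname{Stab}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{qst}{Question}

\begin{document}
\title{Representations of Cubulated Hyperbolic Groups and Coxeter Groups in Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every word-hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is isomorphic to a convex cocompact group of isometries of a finite-dimensional real hyperbolic space. We give a combinatorial criterion, in terms of finite sets attached to the hyperplanes, for such a representation to exist, and show that it can always be met. In particular, every hyperbolic Coxeter group is Kleinian, which solves a problem recorded by Kapovich, and every cubulated hyperbolic group is CAT($-1$).
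\end{abstract}

\section{Introduction}

Right-angled Artin and Coxeter groups are among the main sources of discrete subgroups of Lie groups. They are easy to represent by matrices, and they contain many groups which are not. Crisp and Wiest \cite{cw} embedded closed orientable surface groups in right-angled Artin groups, and Wang \cite{wang} used this to construct discrete representations of surface groups in higher rank. By the later work of Haglund--Wise \cite{hw} and Agol \cite{agol}, the same kind of embedding exists, up to finite index, for every \emph{cubulated hyperbolic group}. By this we mean a word-hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex.

This route naturally leads to Lie groups of higher rank. As Wang shows \cite[Theorem 3]{wang}, the Artin group of a connected, non-complete graph is not a discrete subgroup of any group of rank one. The obstruction comes from the free abelian subgroups of the Artin group, and so it says nothing about hyperbolic subgroups. Surface groups, for instance, are themselves discrete in rank one. It is natural to ask whether higher rank is ever needed for a cubulated hyperbolic group.

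The basic case of this question appears in Kapovich's paper \cite{kap}: is every hyperbolic Coxeter group \emph{Kleinian}, that is, isomorphic to a discrete group of isometries of some real hyperbolic space $\Hyp^n$? He notes that the problem is open even for right-angled groups of virtual cohomological dimension two, and he constructs convex cocompact actions on $\Hyp^n$ for acute, negatively curved, even-sided polygons of finite groups. Felikson and Tumarkin \cite{ft} showed that the answer is negative if the generators are required to act as reflections.

The general results obtained since then have higher-rank targets. Danciger, Gu\'eritaud and Kassel \cite{dgk} gave Anosov representations of hyperbolic right-angled Coxeter groups into groups $O(p,q)$. Together with Lee and Marquis \cite{dgklm}, they gave Anosov representations of all hyperbolic Coxeter groups. The result closest to ours is that of Douba, Fl\'echelles, Weisman and Zhu \cite{dfwz}, who proved that every cubulated hyperbolic group has an Anosov representation into some $SL(d,\R)$.

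We show that rank one always suffices. Write $O^+(n,1)$ for the isometry group of $\Hyp^n$.

\begin{thm}\label{main}
Every cubulated hyperbolic group has a faithful, convex cocompact representation into $O^+(n,1)$ for some $n$.
\end{thm}

The representations have rational entries, and they reproduce the large-scale geometry of the cube complex to any prescribed accuracy. Let $d_X$ be the edge-path metric on the vertex set $X^0$ of a cube complex $X$.

\begin{thm}\label{precise}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. Let $0<\eps<1$ and let $p$ be a prime. Then there are an integer $n$, a faithful representation $\rho:G\to O^+(n,1;\Z[1/p])$, a $\rho$-equivariant map $F:X^0\to\Hyp^n$, and constants $\lambda,c>0$ such that
\begin{equation}\label{homothety}
\big|\,d(F(x),F(y))-\lambda\, d_X(x,y)\,\big|\le \eps\lambda\, d_X(x,y)+c
\end{equation}
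for all $x,y\in X^0$.
\end{thm}

One consequence is a solution of Kapovich's problem. The Coxeter generators will not in general act as reflections.

\begin{thm}\label{coxeter}
A finitely generated Coxeter group is isomorphic to a convex cocompact subgroup of some $O^+(n,1)$ if and only if it is hyperbolic.
\end{thm}

Another concerns the question of whether a hyperbolic group must act properly and cocompactly on a CAT($-1$) space. Moussong \cite{mou} proved this for hyperbolic Coxeter groups, and Brown \cite{brown} for groups with a uniformly $C'(1/6)$ presentation. To our knowledge it was not known for cubulated hyperbolic groups in general.

\begin{thm}\label{cat}
Let $G$ act properly and cocompactly on a CAT(0) cube complex. The following are equivalent:
\begin{itemize}
\item[(i)] $G$ is hyperbolic;
\item[(ii)] $G$ acts properly and cocompactly on a proper CAT($-1$) space;
\item[(iii)] $G$ is isomorphic to a convex cocompact subgroup of some $O^+(n,1)$.
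\end{itemize}
\end{thm}

The method starts from the construction of Haglund and Wise \cite{hw}, which assigns an involution to each hyperplane so that crossing hyperplanes give commuting involutions. We take the involutions to be reflections of $\Hyp^n$. Usually one then asks that the mirrors of disjoint hyperplanes be disjoint, and this requirement is what forces higher rank. We give it up. Typical mirrors will meet at an angle close to $\pi/2$, and the group generated by all the reflections need not be discrete. But the small defects in these angles add up along a geodesic of $X$, just as they do in the embeddings of trees into hyperbolic spaces studied by Burger, Iozzi and Monod \cite{bim}.

The difficulty is to keep the mirrors of crossing hyperplanes exactly perpendicular, with a defect for the other pairs that does not shrink when we pass to deep finite covers. We achieve this by grouping the hyperplanes into quasiconvex \emph{clusters}, and using the incidence vectors of the clusters as normals. The linear algebra is that of the classical lower bound for the eigenvalues of a line graph.

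The proof has two parts. In Section \ref{criterion} we show that a suitable configuration of finite sets, indexed by the hyperplanes, gives a representation satisfying (\ref{homothety}). In Section \ref{finding} we construct such a configuration. The only deep result used there is the separability of quasiconvex subgroups. Section \ref{applications} deduces the remaining theorems.

\section{Preliminaries}

\subsection{Hyperbolic Space}

Let $\R^{n,1}$ have an orthogonal basis $f_1,\dots,f_n,z$ with $\langle f_i,f_i\rangle=1$ and $\langle z,z\rangle=-1$. Then $\Hyp^n$ is the sheet of $\{\langle x,x\rangle=-1\}$ containing $z$, and $\cosh d(x,y)=-\langle x,y\rangle$. The group $O^+(n,1)$ consists of the linear isometries preserving this sheet. For a subring $A$ of $\R$, we write $O^+(n,1;A)$ for its subgroup of matrices with entries in $A$. If $\langle e,e\rangle>0$, the reflection
\[
x\mapsto x-2\,\frac{\langle e,x\rangle}{\langle e,e\rangle}\,e
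\]
lies in $O^+(n,1)$. Reflections in orthogonal vectors commute.

A representation of a finitely generated group into $O^+(n,1)$ is \emph{convex cocompact} if the group acts properly and cocompactly on a nonempty closed convex subset of $\Hyp^n$. It is standard that this holds if and only if an orbit map is a quasi-isometric embedding.

Write $(x|y)_w=\frac12(d(x,w)+d(y,w)-d(x,y))$ for the Gromov product. Fix $\delta_0>0$ such that
\[
(x|y)_w\ge\min\{(x|u)_w,(u|y)_w\}-\delta_0
\]
for all $x,y,u,w\in\Hyp^n$. Any four points lie in a copy of $\Hyp^3$, so $\delta_0$ can be chosen independent of $n$. We need the following familiar local-to-global principle.

\begin{lemma}\label{broken}
Let $y_0,\dots,y_k\in\Hyp^n$. Suppose that $d(y_j,y_{j+1})>6+2\delta_0$ for $0\le j<k$, and that $(y_{j-1}|y_{j+1})_{y_j}\le3$ for $0<j<k$. Then
\[
d(y_0,y_k)\ge\sum_{j=0}^{k-1}\big(d(y_j,y_{j+1})-6-2\delta_0\big).
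\]
\end{lemma}

\begin{proof}
It is enough to show that $(y_0|y_{j+1})_{y_j}\le3+\delta_0$ for $0\le j<k$. This is clear for $j=0$. If it holds for $j-1$, then
\[
(y_0|y_{j-1})_{y_j}=d(y_{j-1},y_j)-(y_0|y_j)_{y_{j-1}}>3+\delta_0 .
\]
On the other hand,
\[
\min\{(y_{j-1}|y_0)_{y_j},(y_0|y_{j+1})_{y_j}\}\le (y_{j-1}|y_{j+1})_{y_j}+\delta_0\le3+\delta_0 .
\]
So the second term of the minimum is at most $3+\delta_0$.
\end{proof}

\subsection{Cube Complexes}

Let $X$ be a CAT(0) cube complex. Paths, geodesics and distances in $X$ always refer to the 1-skeleton. The \emph{carrier} $N(H)$ of a hyperplane $H$ is the 1-skeleton of the union of the cubes meeting $H$. We use the following standard facts \cite{sageev,chepoi,hw}.
\begin{itemize}
\item A path is a geodesic if and only if it crosses no hyperplane twice.
\item Carriers are convex, and crossing hyperplanes have intersecting carriers.
\item Any three vertices have a \emph{median}, a vertex lying on some geodesic between each pair of them.
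\end{itemize}

If a hyperbolic group acts properly and cocompactly on $X$, then $X$ is locally finite and its 1-skeleton has $\delta$-slim triangles for some integer $\delta\ge1$. In such a space, if $k>8\delta$, every geodesic joining the endpoints of a $k$-local geodesic lies in the $3\delta$-neighborhood of that local geodesic \cite[Theorem III.H.1.13]{bh}.

A subgroup is \emph{separable} if it is closed in the profinite topology.

\begin{thm}[Agol \cite{agol}, Haglund--Wise \cite{hw}]\label{sep}
Every quasiconvex subgroup of a cubulated hyperbolic group is separable. In particular, the group is residually finite.
\end{thm}

We use this through its usual geometric consequence.

\begin{lemma}\label{apart}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. Let $I$ be a $G$-set, and let $(Y_i)_{i\in I}$ be nonempty quasiconvex subgraphs of $X$ with $Y_{gi}=gY_i$. Suppose that each vertex lies in $Y_i$ for only finitely many $i$. Then for every $r$ there is a finite-index normal subgroup $G'$ of $G$ such that
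\[
d_X(Y_i,Y_{gi})>r\qquad\text{whenever } g\in G' \text{ and } gi\ne i .
\]
\end{lemma}

\begin{proof}
There are finitely many $G$-orbits of pairs $(i,x)$ with $x$ a vertex of $Y_i$. Hence $\Stab(i)$ acts cocompactly on $Y_i$. It is therefore quasiconvex, and separable by Theorem \ref{sep}.

Choose a ball $B$ such that any two vertices at distance at most $r$ can be moved into $B$ by one element of $G$. Only finitely many $Y_i$ meet $B$. For two distinct indices $i,j$ among these, the set $\{g:gi=j\}$ is empty or a coset of $\Stab(i)$, and it does not contain the identity. So some finite-index normal subgroup misses it. Let $G'$ be the intersection of these finitely many subgroups.

Suppose that $g\in G'$, $gi\ne i$ and $d_X(Y_i,Y_{gi})\le r$. Choose $h$ such that $Y_{hi}$ and $Y_{hgi}$ both meet $B$. Then $hgh\inv\in G'$ sends $hi$ to $hgi$, a contradiction.
\end{proof}

\section{Discrete and Faithful Representations}\label{criterion}

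We will show that $G$ acts on a hyperbolic space in the required way if we can attach a finite set to each hyperplane so that crossing hyperplanes share exactly one element, while most other nearby pairs share none. The exact statement is as follows.

\begin{thm}\label{crit}
Let a group $G$ act on a CAT(0) cube complex $X$. Let $0<\eps<1$, and let $D\ge1$ and $T\ge(8+2\delta_0)/\eps$ be integers. Suppose that we have an integer $M\ge1$, a finite $G$-set $\Omega$, and for each hyperplane $H$ a subset $S_H\subset\Omega$ with $|S_H|=M+1$ and $S_{gH}=gS_H$. Assume the following.
\begin{itemize}
\item[(a)] If $H$ and $K$ cross, then $|S_H\cap S_K|=1$.
\item[(b)] If a geodesic of length $l\le2TM$ crosses $H_1,\dots,H_l$, then $|S_{H_i}\cap S_{H_j}|\le D$ for all $i<j$.
\item[(c)] For each such geodesic, the number of pairs $i<j$ with $S_{H_i}\cap S_{H_j}\ne\emptyset$ is at most $M^2e^{-4DT}/(16D)$.
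\end{itemize}
Put $n=|\Omega|$ and $\lambda=\log(1+2/M)$. Then there are a representation $\rho:G\to O^+(n,1;\Z[1/M])$ and a $\rho$-equivariant map $F:X^0\to\Hyp^n$ satisfying (\ref{homothety}) for some $c>0$.
\end{thm}

We begin with the definition of $\rho$. Index the spacelike basis vectors of $\R^{n,1}$ by $\Omega$, and set
\[
e_H=z+\sum_{\omega\in S_H}f_\omega .
\]
Then
\begin{equation}\label{gram}
\langle e_H,e_H\rangle=M,\qquad \langle e_H,e_K\rangle=|S_H\cap S_K|-1,\qquad \langle e_H,z\rangle=-1 .
\end{equation}
Let $r_H\in O^+(n,1;\Z[1/M])$ be the reflection in $e_H$. By (a), $r_H$ and $r_K$ commute when $H$ and $K$ cross.

Given vertices $x$ and $y$, choose a path from $x$ to $y$, crossing $H_1,\dots,H_l$ in that order, and put
\[
P(x,y)=r_{H_1}r_{H_2}\cdots r_{H_l}.
\]
This product is unchanged by inserting a backtrack or by pushing the path across a square. Since $X$ is simply connected, it does not depend on the path. In particular $P(x,y)P(y,w)=P(x,w)$.

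Let $\pi(g)$ be the isometry fixing $z$ and sending $f_\omega$ to $f_{g\omega}$. Then $\pi(g)e_H=e_{gH}$, and so
\[
\pi(g)P(x,y)\pi(g)\inv=P(gx,gy).
\]
Fix a vertex $o$ and define
\[
\rho(g)=P(o,go)\,\pi(g),\qquad F(x)=P(o,x)\,z .
\]
We have
\begin{align*}
\rho(g)\rho(h)&=P(o,go)\,P(go,gho)\,\pi(gh)=\rho(gh),\\
\rho(g)F(x)&=P(o,go)\,P(go,gx)\,z=F(gx).
\end{align*}
Thus $\rho$ is a representation and $F$ is equivariant. Note also that
\[
d(F(x),F(y))=d(z,P(x,y)z).
\]

The next lemma computes this distance, up to a bounded error, for points that are not too far apart.

\begin{lemma}\label{local}
If $d_X(x,y)=l\le2TM$, then $|d(F(x),F(y))-\lambda l|\le2$.
\end{lemma}

\begin{proof}
Let a geodesic from $x$ to $y$ cross $H_1,\dots,H_l$ in order, and put
\[
\kappa_{ij}=1-|S_{H_i}\cap S_{H_j}|=-\langle e_{H_i},e_{H_j}\rangle .
\]
Write each $r_H$ as $\mathrm{Id}-\frac2M\langle e_H,\cdot\,\rangle e_H$ and expand the product $P(x,y)$. Using (\ref{gram}), we obtain
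\begin{equation}\label{expansion}
\cosh d(F(x),F(y))=1+\sum_{s=1}^{l}\Big(\frac2M\Big)^{s}\sum_{i_1<\dots<i_s}\kappa_{i_1i_2}\kappa_{i_2i_3}\cdots\kappa_{i_{s-1}i_s},
\end{equation}
where the product is $1$ when $s=1$. If every $\kappa_{ij}$ were equal to $1$, the right side would be $(1+2/M)^l=e^{\lambda l}$.

Let $E$ be the number of pairs $i<j$ with $\kappa_{ij}\ne1$. For $s\ge2$, at most $E\binom{l}{s-2}$ sequences $i_1<\dots<i_s$ contain such a pair. By (b) we have $|\kappa_{ij}|\le D$, so for each of these sequences the product in (\ref{expansion}) differs from $1$ by at most $2D^{s-1}$. Therefore
\begin{align*}
\big|\cosh d(F(x),F(y))-e^{\lambda l}\big|
&\le\sum_{s\ge2}\Big(\frac2M\Big)^s\,2D^{s-1}\,E\,\frac{l^{s-2}}{(s-2)!}\\
&=\frac{8DE}{M^2}\,e^{2Dl/M}\ \le\ \frac12 ,
\end{align*}
by (c) and $l\le 2TM$. Since $e^{\lambda l}\ge1$ and $\cosh t\le e^t\le2\cosh t$ for $t\ge0$, it follows that
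\[
\tfrac12e^{\lambda l}\le e^{d(F(x),F(y))}\le3e^{\lambda l}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Put $m=TM$. Since $M\log(1+2/M)\ge\log3>1$, we have
\begin{equation}\label{long}
\lambda m>T\ge(8+2\delta_0)/\eps .
\end{equation}
Let $x=x_0,x_1,\dots,x_l=y$ be a geodesic of any length. Put $k=\lfloor l/m\rfloor$ and $y_j=F(x_{jm})$ for $0\le j\le k$. Lemma \ref{local} gives
\[
|d(y_j,y_{j+1})-\lambda m|\le2,\qquad d(y_{j-1},y_{j+1})\ge2\lambda m-2 .
\]
Hence $(y_{j-1}|y_{j+1})_{y_j}\le3$, and $d(y_j,y_{j+1})>6+2\delta_0$ by (\ref{long}). By Lemma \ref{broken} and the triangle inequality,
\[
k(\lambda m-8-2\delta_0)\le d(y_0,y_k)\le k(\lambda m+2).
\]
Using (\ref{long}) again, $|d(y_0,y_k)-\lambda mk|\le\eps\lambda mk\le\eps\lambda l$. Finally, $0\le l-mk<m$, and $d(y_k,F(y))\le\lambda m+2$ by Lemma \ref{local}. So (\ref{homothety}) holds with $c=2\lambda m+2$.
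\end{proof}

\section{Finding Hyperplane Configurations}\label{finding}

Throughout this section, $G$ is a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. We fix $0<\eps<1$ and a prime $p$.

\begin{thm}\label{config}
There are $D$, $T$, $M$, $\Omega$ and $(S_H)$ satisfying the hypotheses of Theorem \ref{crit}, with $M$ a power of $p$.
\end{thm}

We use two finite-index subgroups. The first colors the hyperplanes and determines $M$. The second is chosen after $M$, and makes $\Omega$ finite without changing $M$.

The order in which the constants are chosen matters. Let $\delta\ge1$ be an integer slimness constant for the 1-skeleton of $X$, and put $Q=3\delta+1$. Choose an integer $D\ge1$ such that, for each vertex $x$, at most $D$ hyperplanes $H$ satisfy $d_X(x,N(H))\le Q$. These constants depend only on $X$. Next choose integers
\begin{equation}\label{constants}
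T\ge(8+2\delta_0)/\eps,\qquad R\ge\max\{8\delta+3,\ 2Q+1,\ 224\,D^2T^2e^{4DT}\}.
\end{equation}

\subsection{Colors and Clusters}

Apply Lemma \ref{apart} to the carriers of the hyperplanes, with $r=R$. We obtain a finite-index normal subgroup $G_1$. Call the $G_1$-orbit of a hyperplane its \emph{color}. There are finitely many colors, $G$ permutes them, and
\begin{equation}\label{colors}
d_X(N(H),N(K))>R\quad\text{if $H\ne K$ have the same color.}
\end{equation}
In particular, crossing hyperplanes have different colors.

Let $M$ be a power of $p$ which is at least $R$ and at least the number of colors. Add unused colors, fixed by $G$, until there are exactly $M+2$ colors.

For two distinct colors $a$ and $b$, form the graph whose vertices are the hyperplanes of color $a$ or $b$, with an edge for each crossing pair. A \emph{cluster of type $\{a,b\}$} is a connected component of this graph. We allow components with a single vertex, and we regard the type as part of the data of a cluster.

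A hyperplane of color $a$ lies in exactly one cluster of type $\{a,b\}$ for each $b\ne a$, and in no others. So it lies in exactly $M+1$ clusters. Two hyperplanes of different colors lie in at most one common cluster, and in exactly one if they cross. The group $G$ permutes the clusters, and $G_1$ preserves their types.

For a cluster $C$, let
\[
Y_C=\bigcup_{H\in C}N(H).
\]
This is a connected subgraph of $X$. The next lemma shows that it is quasiconvex, with a constant that does not depend on $R$ or $M$.

\begin{lemma}\label{qc}
If $\gamma$ is a geodesic of $X$ joining two vertices of $Y_C$, then every vertex of $\gamma$ is within distance $Q$ of $Y_C$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a shortest path in the graph $Y_C$ with the same endpoints as $\gamma$. Let $\beta$ be a subpath of $\alpha$ of length at most $R$, from a vertex $u$ to a vertex $v$. We claim that $\beta$ is a geodesic of $X$. By the minimality of $\alpha$, it is enough to find a geodesic of $X$ from $u$ to $v$ inside $Y_C$.

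By (\ref{colors}), $\beta$ meets the carrier of at most one hyperplane of each color. Since $\beta$ is connected, either it lies in a single carrier $N(H)$, or it lies in $N(H)\cup N(K)$ with $N(H)\cap N(K)\ne\emptyset$, where $H,K\in C$.

If $u$ and $v$ lie in the same one of these carriers, convexity gives the required geodesic. Otherwise, say $u\in N(H)$ and $v\in N(K)$, and choose a vertex $w\in N(H)\cap N(K)$. The median of $u,v,w$ lies in both carriers, by convexity, and it lies on a geodesic from $u$ to $v$. That geodesic is contained in $N(H)\cup N(K)$. This proves the claim.

Thus $\alpha$ is an $(R-2)$-local geodesic in the metric graph underlying $X$. As $R-2>8\delta$, the geodesic $\gamma$ lies in the $3\delta$-neighborhood of $\alpha$.
\end{proof}

\subsection{Clusters Along a Geodesic}

A hyperplane lies in $M+1$ clusters, and $M$ is very large. The point of the following lemma is that a geodesic leaving the hyperplane can follow only $D$ of them.

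\begin{lemma}\label{count}
Let $x_0,\dots,x_l$ be a geodesic, and let $H_i$ be the hyperplane crossed between $x_{i-1}$ and $x_i$. For $i<j$, let $k_{ij}$ be the number of clusters containing both $H_i$ and $H_j$. Then $k_{ij}\le D$ for all $i<j$, and
\[
\#\{(i,j): i<j,\ k_{ij}\ne0\}\le3Dl+2Dl^2/R .
\]
\end{lemma}

\begin{proof}
The hyperplanes $H_i$ are distinct, and $x_i\in N(H_i)$. Let $s(i)$ be the least $s>i$ with $d_X(x_s,N(H_i))>Q$, and put $s(i)=\infty$ if there is none. We consider two kinds of pairs.

Suppose first that $i<j<s(i)$. Then $d_X(x_j,N(H_i))\le Q$. For each $j$ there are at most $D$ such $i$, so there are at most $Dl$ pairs of this kind. By (\ref{colors}), $H_i$ and $H_j$ have different colors, so $k_{ij}\le1$.

Now suppose that $j\ge s=s(i)$, and let $C$ be a cluster containing $H_i$ and $H_j$. The vertex $x_s$ lies on a geodesic from $x_i$ to $x_j$. By Lemma \ref{qc}, there is $K\in C$ with $d_X(x_s,N(K))\le Q$. The definition of $s$ gives $K\ne H_i$ and $d_X(x_s,N(H_i))=Q+1$. So the carriers of $K$ and $H_i$ are within distance $2Q+1\le R$, and by (\ref{colors}) their colors differ. These two colors give the type of $C$, so $C$ is determined by $H_i$ and $K$.

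There are at most $D$ hyperplanes $K$ with $d_X(x_s,N(K))\le Q$. Hence $C$ belongs to a list of at most $D$ clusters which depends on $i$ but not on $j$. In particular $k_{ij}\le D$.

By (\ref{colors}), two of the hyperplanes $H_1,\dots,H_l$ with the same color have indices differing by more than $R$. So any cluster contains at most $2(l/R+1)$ of them. For each $i$, there are therefore at most $2D(l/R+1)$ indices $j\ge s(i)$ with $k_{ij}\ne0$. The total number of pairs with $k_{ij}\neq0$ is at most $Dl+2Dl(l/R+1)$.
\end{proof}

\subsection{Passing to a Finite Set}

\begin{proof}[Proof of Theorem \ref{config}]
The graphs $Y_C$ are quasiconvex by Lemma \ref{qc}, and each vertex lies in $Y_C$ for only finitely many clusters $C$. Apply Lemma \ref{apart} to this family with $r=2TM$, and intersect the resulting subgroup with $G_1$. This gives a finite-index normal subgroup $G_2$ of $G$, contained in $G_1$, such that
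\begin{equation}\label{deep}
d_X(Y_C,Y_{gC})>2TM\quad\text{if $g\in G_2$ and $gC\ne C$.}
\end{equation}

Let $\Omega$ be the set of $G_2$-orbits of clusters. It is finite, because $G_2$ has finitely many orbits of hyperplanes and each hyperplane lies in finitely many clusters. Since $G_2$ is normal, $G$ acts on $\Omega$. Define
\[
S_H=\{\,G_2\cdot C : C \text{ is a cluster containing } H\,\}.
\]
Then $S_{gH}=gS_H$. The $M+1$ clusters containing $H$ have different types, and $G_2$ preserves types, so $|S_H|=M+1$.

Suppose that $H$ and $K$ cross, and let their colors be $a\ne b$. An element of $S_H\cap S_K$ must have type $\{a,b\}$. Each of $S_H$ and $S_K$ has exactly one element of that type, namely the orbit of the cluster containing both hyperplanes. This proves (a).

Next, let a geodesic of length $l\le2TM$ cross $H_1,\dots,H_l$. If $H_i\in C$ and $H_j\in C'$, then $d_X(Y_C,Y_{C'})\le2TM$. By (\ref{deep}), $C$ and $C'$ lie in the same $G_2$-orbit only if they are equal. Hence $|S_{H_i}\cap S_{H_j}|=k_{ij}$, and (b) follows from Lemma \ref{count}.

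By the same lemma, and since $M\ge R$, the number of pairs with $S_{H_i}\cap S_{H_j}\neq\emptyset$ is at most
\[
6DTM+\frac{8DT^2M^2}{R}\ \le\ \frac{14DT^2M^2}{R}\ \le\ \frac{M^2e^{-4DT}}{16D}.
\]
The last inequality is the choice of $R$ in (\ref{constants}). This proves (c).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{precise}]
Theorems \ref{config} and \ref{crit} give a representation $\rho:G\to O^+(n,1;\Z[1/p])$ and an equivariant map $F$ satisfying (\ref{homothety}). Since $\eps<1$, the map $F$ is a quasi-isometric embedding. The action on $X$ is proper and cocompact, so the orbit map $g\mapsto\rho(g)F(o)=F(go)$ is also a quasi-isometric embedding. Thus $\rho$ is convex cocompact and has finite kernel.

By Theorem \ref{sep}, $G$ has a finite quotient into which this kernel injects. Add to $\R^{n,1}$, as a positive definite orthogonal summand, the regular permutation representation of that quotient. The new representation is faithful and still has entries in $\Z[1/p]$. It preserves the original $\Hyp^n$ as a totally geodesic subspace, so (\ref{homothety}) and convex cocompactness still hold.
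\end{proof}

\section{Applications and Lattices}\label{applications}

\begin{proof}[Proof of Theorem \ref{cat}]
Theorem \ref{main} shows that (i) implies (iii). A closed convex subset of $\Hyp^n$ is a proper CAT($-1$) space, so (iii) implies (ii). A CAT($-1$) space is Gromov hyperbolic, so (ii) implies (i) by the \v{S}varc--Milnor lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coxeter}]
Convex cocompact groups are hyperbolic. Conversely, Niblo and Reeves \cite{nr} proved that a hyperbolic Coxeter group acts properly and cocompactly on a CAT(0) cube complex, so Theorem \ref{main} applies.
\end{proof}

Every cubulation theorem for hyperbolic groups now produces Kleinian groups. We record three instances.

\begin{thm}
Each of the following groups is isomorphic to a convex cocompact subgroup of some $O^+(n,1)$, and in particular is CAT($-1$):
\begin{itemize}
\item a group with a finite $C'(1/6)$ presentation;
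\item a hyperbolic group of the form $F_k\rtimes\Z$, with $F_k$ free of finite rank;
\item with probability tending to one, a random group at density less than $1/6$.
\end{itemize}
\end{thm}

\begin{proof}
These groups are hyperbolic and act properly and cocompactly on CAT(0) cube complexes, by Wise \cite{wise}, Hagen--Wise \cite{hagenwise} and Ollivier--Wise \cite{ow} respectively.
\end{proof}

Theorem \ref{precise} also places every cubulated hyperbolic group inside the $S$-arithmetic group $O^+(n,1;\Z[1/p])$, in such a way that the image is already discrete at the real place. It does not place the group in a lattice of $O^+(n,1)$ itself. The reflections $r_H$ involve the denominator $M$, and the proof needs $M$ to be large. We leave the following question open.

\begin{qst}
Does every cubulated hyperbolic group have a finite-index subgroup which is isomorphic to a convex cocompact subgroup of an arithmetic lattice in some $O^+(n,1)$?
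\end{qst}

\end{document}
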